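\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{innerthm}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{maincor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\as}{\boldsymbol{\alpha}}
\newcommand{\bs}{\boldsymbol{\beta}}
\renewcommand{\d}{\partial}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HFL}{\widehat{HFL}}
\newcommand{\HFt}{\widetilde{HFK}}
\DeclareMathOperator{\rk}{rank}

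\title{Basepoint maps and nullhomologous Floer simple knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A knot $K\subset Y$ is Floer simple if $\HFK(Y,K)$ and $\HF(Y)$ have the same dimension. We prove that a nullhomologous Floer simple knot is trivial, provided its exterior contains no nonseparating incompressible torus. This covers all nullhomologous knots in rational homology spheres and in closed hyperbolic 3-manifolds. With totally twisted coefficients, we classify the nullhomologous Floer simple knots in every closed oriented 3-manifold. Both results follow from a relation between the basepoint maps $\Phi$ and $\Psi$, which we obtain by formally differentiating the square of the differential on a diagram for a band move.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Knot Floer homology, due to Ozsv\'ath and Szab\'o \cite{OSKnots} and to Rasmussen \cite{RasThesis}, assigns a vector space $\HFK(Y,K)$ over $\F=\Z/2$ to a nullhomologous knot $K$ in a closed oriented 3-manifold $Y$. It is the first page of a spectral sequence converging to $\HF(Y)$, so
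\begin{equation}\label{eq:basic}
\dim \HFK(Y,K)\ge \dim \HF(Y).
\end{equation}
A knot for which equality holds is called \emph{Floer simple}. The notion makes sense for rationally nullhomologous knots as well, and it is central to the approach of Hedden \cite{Hedden} and Rasmussen \cite{RasLens} to the Berge conjecture.

This paper concerns the question of which nullhomologous knots are Floer simple. The unknot always is, so the question asks whether the dimension of $\HFK$ detects the unknot in $Y$. In $S^3$ it does, because $\HFK$ detects the genus \cite{OSGenus}. When $\HF(Y)$ is large, genus detection is not enough, since the generators in the extremal Alexander gradings could survive to $\HF(Y)$. This happens for the \emph{Borromean knots}, the bindings of the open books on $\#^{2g}S^1\times S^2$ with identity monodromy, which are Floer simple \cite[Sec.~9]{OSKnots}.

Several cases are known. Ni showed that the Floer simple knots in $\#^nS^1\times S^2$ are essentially the Borromean knots, answering a question of Ozsv\'ath \cite{NiActions}. The statement that a Floer simple knot in an integer homology sphere is trivial is contained in a theorem of Eftekhary \cite{Eftekhary}, as the case of surgery coefficient one. Li and Ye treated nullhomologous knots in L-spaces \cite{LiYe}. Baldwin and Vela-Vick showed that a fibered knot is not Floer simple unless the ambient manifold is $\#^nS^1\times S^2$ \cite{BVV}. Our arguments are independent of these results.

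The answer is cleanest with coefficients in the field of fractions $\Lambda$ of the group ring $\F[H_2(Y;\Z)]$. The inequality \eqref{eq:basic} still holds, and if $Y$ is a rational homology sphere then $\Lambda=\F$.

\begin{mainthm}{A}\label{thm:A}
Let $K$ be a nullhomologous knot in a closed oriented 3-manifold $Y$. Then
\[\dim_\Lambda\HFK(Y,K;\Lambda)=\dim_\Lambda\HF(Y;\Lambda)\]
if and only if $K$ is the unknot or $Y\setminus K$ contains a nonseparating sphere. In the second case both sides are zero.
\end{mainthm}

With untwisted coefficients the Borromean knots must be allowed for. The Borromean knot of genus $g$ lies in a manifold with $b_1=2g$, and its exterior contains nonseparating tori. Every nontrivial example has similar features:

\begin{mainthm}{B}\label{thm:B}
Let $K\subset Y$ be a nontrivial nullhomologous knot with $\dim_\F\HFK(Y,K)=\dim_\F\HF(Y)$. Then $2g(K)\le b_1(Y)$, and the exterior of $K$ contains a nonseparating incompressible torus.
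\end{mainthm}

Thus the dimension of $\HFK$ detects the unknot among nullhomologous knots in every rational homology sphere and every closed hyperbolic 3-manifold. Moreover, no nullhomologous hyperbolic knot in any 3-manifold is Floer simple. We do not obtain a complete classification over $\F$: we have not decided whether the Borromean knots are the only Floer simple examples with irreducible exterior among the knots that Theorem~\ref{thm:B} allows.

Ni proved that the unlinks are the only Floer simple links in $S^3$ \cite{NiActions}. Theorem~\ref{thm:B} extends this. The individual components of the link below need not be nullhomologous.

\begin{maincor}{C}\label{cor:C}
Let $L$ be a nullhomologous oriented link with $n$ components in a rational homology sphere $Y$. Then $\dim\HFK(Y,L)=2^{n-1}\dim\HF(Y)$ if and only if $L$ is the unlink.
\end{maincor}

All three statements are deduced from a strengthening of \eqref{eq:basic}, which is sharp for the trefoil.

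\begin{mainthm}{D}\label{thm:D}
Let $K\subset Y$ bound a connected Seifert surface $S$ of genus $g\ge1$. Suppose that $\kk=\Lambda$, or that $\kk=\F$ and $H_1(S;\Q)\to H_1(Y;\Q)$ is not injective. Then
\[\dim\HFK(Y,K;\kk)\ \ge\ \dim\HF(Y;\kk)+2\dim\HFK(Y,K,[S],g;\kk).\]
\end{mainthm}

The proof uses the basepoint maps $\Phi$ and $\Psi$ of Sarkar \cite{SarkarMoving}. In his computation of the basepoint moving map, Zemke \cite{Zemke} treats them as formal derivatives of the differential. He gives each basepoint its own variable, so that $\d^2$ is a nonzero polynomial, and derives relations by differentiating the formula for $\d^2$. We apply this method to a diagram with six marked points, which represents both $K$ and the link obtained by cutting a band of $S$. A third derivative of $\d^2$ shows that, in the top Alexander grading, the kernel of $\Psi$ is contained in the image of $\Phi$ (Proposition~\ref{prop:main}).

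The closest earlier results of this kind are those of Baldwin and Vela-Vick for fibered knots \cite{BVV}, and of Ni for knots whose top group lies in a single $\Z/2$-grading \cite{NiNext}. Bhat, Li and Ye ask whether $\Phi$ and $\Psi$ are nonzero for every nontrivial knot in $S^3$, or more generally in a manifold with $b_1<2$ \cite[Sec.~1.2]{BLY}. Our argument also answers the Heegaard Floer part of that question.

\subsection{Organization}
Section~\ref{sec:complexes} describes the complexes we use and collects the results we quote. Section~\ref{sec:maps} reviews $\Phi$, $\Psi$ and the homology action. In Section~\ref{sec:band} we construct diagrams for band moves, and compute their gradings and the square of their differential. Section~\ref{sec:relations} proves the relation between $\Phi$ and $\Psi$. Section~\ref{sec:simple} contains the proofs of the results stated above.

\section{Background on the link Floer complexes}\label{sec:complexes}

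Throughout, $Y$ is closed, connected and oriented, links are oriented and nullhomologous, and $\kk$ is $\F$ or $\Lambda$. We usually drop $Y$ and $\kk$ from the notation. Seifert surfaces have no closed components.

\subsection{Summary of the groups}
We use three versions of link Floer homology \cite{OSKnots,OSLinks}. In each, the differential counts disks which miss all of the basepoints.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|l|}\hline
Group & Link & Basepoints\\ \hline
$\HFK(K)$ & a knot & one pair\\ \hline
$\HFt(K)$ & a knot & two pairs\\ \hline
$\HFL(L)$ & two components & one pair on each component\\ \hline
\end{tabular}
\end{center}

\subsection{Twisted coefficients and the map \texorpdfstring{$\d$}{d}}
Let $(\Sigma,\as,\bs)$ be a Heegaard diagram for $Y$ with marked points $q_1,\dots,q_r$. We call it \emph{admissible} if every nonzero periodic domain which vanishes at all the marked points has multiplicities of both signs.

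For an oriented curve or arc $\zeta\subset\Sigma$ and a class of disks $\phi$, let $m(\zeta,\phi)$ be the sum of the changes in the multiplicity of $\phi$ as $\zeta$ crosses the $\as$-curves. Fix closed curves $\zeta_1,\dots,\zeta_b\subset \Sigma$ forming a basis of $H_1(Y)/\mathrm{Tors}$. This identifies $\Lambda$ with $\F(t_1,\dots,t_b)$. Set $t^\phi=\prod_k t_k^{m(\zeta_k,\phi)}$ if $\kk=\Lambda$, and $t^\phi=1$ if $\kk=\F$ (compare \cite[Sec.~8]{OSProperties}). Since the $\zeta_k$ are closed, $t^\phi=1$ whenever the domain of $\phi$ is a component of $\Sigma\setminus\as$ or of $\Sigma\setminus\bs$.

On the free $\kk[[X_1,\dots,X_r]]$-module generated by $\mathbb{T}_\alpha\cap\mathbb{T}_\beta$, define
\[\d\x=\sum_{\y}\ \sum_{\substack{\phi\in\pi_2(\x,\y)\\ \mu(\phi)=1}}\#\widehat{\mathcal M}(\phi)\,t^\phi\,X_1^{n_{q_1}(\phi)}\cdots X_r^{n_{q_r}(\phi)}\,\y .\]
By admissibility, finitely many classes contribute to each monomial. The map $\d$ reverses the $\Z/2$-grading given by the signs of the intersection points.

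\begin{lem}\label{lem:square}
Suppose that $\Sigma\setminus\as$ and $\Sigma\setminus\bs$ each have two components. Then $\d^2=\sum_{E}\prod_{q_k\in E}X_k$, where $E$ ranges over these four components.
\end{lem}

\begin{proof}
The argument is that of \cite[Lem.~2.1]{Zemke}. The ends of the index two moduli spaces are broken strips and boundary degenerations. By \cite[Thm.~5.5]{OSLinks}, the domain of such a boundary degeneration is one of the components $E$, and each $E$ has count $1$ modulo $2$. Its twisting weight is $1$.
\end{proof}

\subsection{Alexander gradings}\label{subsec:gradings}
A diagram for a link comes from a gradient-like vector field for which the link is a union of flowlines. Given a generator $\x$, we modify this field near the flowlines through the points of $\x$, obtaining a nonvanishing field $v_\x$ on the link exterior. Along the boundary of the exterior, the meridional direction trivializes $v_\x^\perp$. The Alexander grading $a_S(\x)$ determined by a Seifert surface $S$ is half the evaluation of the relative Euler class of $v_\x^\perp$ on $[S]$, with the sign chosen so that
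\[a_S(\x)-a_S(\y)=n_{\mathbf z}(\phi)-n_{\mathbf w}(\phi)\qquad\text{for }\phi\in\pi_2(\x,\y).\]
For any two generators, let $\eta(\x,\y)$ be a 1-cycle running from $\x$ to $\y$ along $\as$ and back along $\bs$. Up to a universal sign, $a_S(\x)-a_S(\y)$ is the intersection number $S\cdot\eta(\x,\y)$. See \cite{OSLinks,JuhaszDecomp}. We write $\HFK(K,[S],j)$ for the summand in grading $j$, and similarly for the other groups.

\begin{prop}\label{prop:known}
The following hold for $\kk=\F$ and $\kk=\Lambda$.
\begin{enumerate}
\item\label{it:adj} If $S$ is a Seifert surface for a link with $n$ pairs of basepoints, then the link Floer homology vanishes in the gradings $j$ with $2|j|>n-\chi(S)$.
\item\label{it:sym} $\dim\HFK(K,[S],j)=\dim\HFK(K,[S],-j)$.
\item\label{it:top} If the exterior of $K$ is irreducible and $S$ has the minimal genus $g$ among Seifert surfaces in its relative homology class, then $\HFK(K,[S],g)\neq0$.
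\item\label{it:closed} $\HF(Y;\F)\ne0$ for all $Y$, while $\HF(Y;\Lambda)=0$ if and only if $Y$ contains a nonseparating sphere.
\item\label{it:sum} If $K\subset Y_1$, then passing from $Y_1$ to $Y_1\# Y_2$ multiplies both $\dim\HFK$ and $\dim\HF$ by $\dim\HF(Y_2)$.
\end{enumerate}
\end{prop}

These are known results. Statements \eqref{it:adj}, \eqref{it:sym} and \eqref{it:sum} are the adjunction inequality, conjugation symmetry and the K\"unneth formula \cite{OSKnots,OSProperties,JuhaszPolytope}. Statement \eqref{it:top} is proved over $\F$ in \cite{JuhaszDecomp}; for twisted coefficients see \cite{NiSpheres}. The argument of \cite{JuhaszDecomp} in fact applies to both fields, since it identifies complexes disk by disk along a sutured hierarchy, and ends with a product, whose homology has dimension one for any twisting. For \eqref{it:closed}, see \cite{OSGenus,NiSpheres,AL}.

\section{The maps \texorpdfstring{$\Phi$, $\Psi$ and $A_\zeta$}{Phi, Psi and A}}\label{sec:maps}

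Take a diagram for a knot $K$ with one or two pairs of basepoints. Assign the variable $U$ to every $\mathbf w$-basepoint and $V$ to every $\mathbf z$-basepoint, so that $\d^2=0$. Following \cite{SarkarMoving,Zemke}, set
\[\Phi=\Big(\frac{d}{dU}\d\Big)\Big|_{U=V=0}\qquad\text{and}\qquad\Psi=\Big(\frac{d}{dV}\d\Big)\Big|_{U=V=0}.\]
Differentiating $\d^2=0$ shows that these induce endomorphisms of $\HFK(K)$ or $\HFt(K)$, which we denote by the same letters. The map $\Phi$ raises the Alexander grading by one, and $\Psi$ lowers it by one. If $F$ is a $\kk[[U,V]]$-linear chain map, then differentiating $F\d=\d F$ shows that $F$ commutes with $\Phi$ and $\Psi$ on homology. In particular, they do not depend on the diagram \cite[Lem.~3.2]{Zemke}.

\begin{lem}\label{lem:quasi}
There is an isomorphism $\HFt(K)\cong\HFK(K)\oplus\HFK(K)$ under which $\Phi$ and $\Psi$ act diagonally. The Alexander gradings of the two summands are shifted by $+\frac12$ and $-\frac12$.
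\end{lem}

\begin{proof}
Add a pair $(w,z)$ to a diagram with basepoints $(w',z')$ by quasi-stabilization. According to \cite[Prop.~5.3]{Zemke}, for a sufficiently stretched almost complex structure the new differential is
\[\begin{pmatrix}\d&U_w+U_{w'}\\ V_z+V_{z'}&\d\end{pmatrix}.\]
The proof counts disks one class at a time, so it applies over $\Lambda$. The two classes contributing to an off-diagonal entry differ by components of $\Sigma\setminus\as$ and $\Sigma\setminus\bs$, and so have the same weight. Hence the off-diagonal entries vanish when $U_w=U_{w'}$ and $V_z=V_{z'}$.
\end{proof}

\begin{lem}\label{lem:ranks}
For the maps on $\HFK(Y,K)$ we have
\[\dim\HFK(Y,K)-\dim\HF(Y)\ge\rk\Phi+\rk\Psi .\]
\end{lem}

\begin{proof}
Setting $U=0$ and $V=1$ gives a filtered complex which computes $\HF(Y)$. The first page of its spectral sequence is $\HFK(Y,K)$, with differential $\Psi$. So the left side is at least $2\rk\Psi$. Exchanging $U$ and $V$ shows that it is also at least $2\rk\Phi$.
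\end{proof}

Now take a diagram for a two-component link $L$. Let $\zeta\subset\Sigma$ be a closed curve, or an arc whose endpoints are basepoints. Weight each disk in the complex for $\HFL(L)$ by an extra factor $s^{m(\zeta,\phi)}$, and differentiate the differential at $s=1$. This gives a grading preserving map
\[A_\zeta\colon\HFL(L)\to\HFL(L),\]
which is Ni's homology action \cite{NiActions}. Up to rescaling generators, the weighted complex depends only on the values of $m(\zeta,\cdot)$ on periodic domains, and it is a link Floer complex with twisted coefficients. The Leibniz rule therefore shows, for either choice of $\kk$, that $A_\zeta$ is independent of the diagram and depends only on the class of $\zeta$ in $H_1(Y,L)/\mathrm{Tors}$. It is additive in $\zeta$.

\begin{lem}\label{lem:closedcurve}
Let $\zeta$ be a closed curve. If $\kk=\Lambda$, or if $[\zeta]=0$ in $H_1(Y;\Q)$, then $A_\zeta=0$.
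\end{lem}

\begin{proof}
The second case is immediate. In the first, we may assume that $\zeta=\zeta_k$. Let $\delta$ be the $\F$-linear operator on chains which applies $t_k\frac{d}{dt_k}$ to the coefficients. The Leibniz rule gives $A_{\zeta_k}=\delta\d+\d\delta$, so $A_{\zeta_k}$ sends cycles to boundaries.
\end{proof}

\section{Preliminaries on band diagrams}\label{sec:band}

In this section, $L$ is a two-component link, $B$ is an oriented band joining its components, and $K$ is the knot obtained by surgery along $B$. We orient $B$ so that $\d B=K-L$. Let $\lambda$ be the core of $B$, an arc between the components of $L$. We fix Seifert surfaces $S_L$ and $S_K$ with $[S_K]=[S_L+B]$, and write $a_L$ and $a_K$ for the corresponding Alexander gradings.

\subsection{Topological preliminaries}
We realize the band move by moving two basepoints around an intersection point. Such diagrams appear in work of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS} and of Sarkar \cite{SarkarTau}.

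\begin{define}
A \emph{band diagram} for $(L,B)$ is an admissible diagram $(\Sigma,\as,\bs)$ with marked points $\mathbf w=\{w_0,w_1\}$, $\mathbf p=\{p_0,p_1\}$ and $\mathbf z=\{z_0,z_1\}$, such that the following hold.
\begin{enumerate}
\item The basepoints $(\mathbf w,\mathbf z)$ give a diagram for $K$, and $(\mathbf p,\mathbf z)$ give a diagram for $L$.
\item There is a disk $D\subset\Sigma$ around a point $q\in\alpha_0\cap\beta_0$ in which the diagram is as in Figure~\ref{fig:local}. An arc in $D$ from $p_0$ to $p_1$ represents $\pm[\lambda]\in H_1(Y,L)$.
\item The two components of $\Sigma\setminus\as$ contain $\{z_0,p_0,w_0\}$ and $\{z_1,p_1,w_1\}$. The two components of $\Sigma\setminus\bs$ contain $\{z_0,p_0,w_1\}$ and $\{z_1,p_1,w_0\}$.
\end{enumerate}
\end{define}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.05]
\draw[dashed] (0,0) circle (1.5);
\draw[thick,red] (0,-1.5)--(0,1.5) node[above]{$\alpha_0$};
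\draw[thick,blue] (-1.5,0)--(1.5,0) node[right]{$\beta_0$};
\fill (0,0) circle (1.4pt) node[above right]{$q$};
\fill (-.7,.6) circle (1.4pt) node[above]{$w_0$};
\fill (.7,.6) circle (1.4pt) node[above]{$p_1$};
\fill (-.7,-.6) circle (1.4pt) node[below]{$p_0$};
\fill (.7,-.6) circle (1.4pt) node[below]{$w_1$};
\end{tikzpicture}
\caption{The disk $D$ in a band diagram.}\label{fig:local}
\end{figure}

\begin{lem}\label{lem:exists}
Every pair $(L,B)$ has a band diagram.
\end{lem}

\begin{proof}
Let $D$ be the unit disk in the $(x,y)$-plane, with the four marked points at $(\pm\frac12,\pm\frac12)$ as in Figure~\ref{fig:local}. Regard $D$ as $D\times\{0\}$ inside the ball $N=D\times[-1,1]$, and put
\[e_0=(-\tfrac12,0,-\tfrac12),\quad e_1=(\tfrac12,0,-\tfrac12),\quad e_0'=(0,-\tfrac12,\tfrac12),\quad e_1'=(0,\tfrac12,\tfrac12).\]
The four broken lines $e_ip_ie_i'$ and $e_iw_ie_{1-i}'$ bound a saddle-shaped disk, tangent to $D$ at the origin $q$. We identify a neighborhood of $B$ with $N$ so that $B$ is this disk, with the sides $e_ip_ie_i'$ on $L$ and the other two sides on $K$. We arrange that both links leave $N$ vertically, downward from the $e_i$ and upward from the $e_i'$.

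Outside $N$, the two links agree and consist of two arcs. Consider the exterior of $N\cup L$, with three sutures: $\d D$ and a meridian of each arc. Both $R_+$ and $R_-$ are pairs of pants, so this sutured manifold is balanced. It has an admissible diagram $(\Sigma^\circ,\as^\circ,\bs^\circ)$ by \cite{JuhaszDiscs}. Let $\Sigma$ be the union of $\Sigma^\circ$, the disk $D$, and two meridian disks with centers $z_0$ and $z_1$. Here $z_i$ lies on the component of $L$ through $p_i$. Then $\Sigma$ is a Heegaard surface for $Y$.

The rectangle $\{x=0\}$ in the lower half of $N$ extends through the lower compression body to a disk. Its boundary is a curve $\alpha_0\subset\Sigma$ disjoint from $\as^\circ$. The disk misses $K\cup L$ and separates the two lower arcs of either link. In the same way, the rectangle $\{y=0\}$ in the upper half of $N$ gives a curve $\beta_0$. With $\as=\as^\circ\cup\{\alpha_0\}$ and $\bs=\bs^\circ\cup\{\beta_0\}$, conditions (1)--(3) hold.

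A periodic domain which vanishes at all six marked points vanishes on $D$, so neither $\alpha_0$ nor $\beta_0$ occurs in its boundary. It is therefore a periodic domain of $(\Sigma^\circ,\as^\circ,\bs^\circ)$, and admissibility follows.
\end{proof}

From now on, band diagrams are those constructed in this proof. After finger moves in $\Sigma^\circ$, made before achieving admissibility, we may assume that some generator contains $q$.

\subsection{Comparing the Alexander gradings}
For $\phi\in\pi_2(\x,\y)$, the vertex relation at $q$ reads
\begin{equation}\label{eq:vertex}
n_{\mathbf w}(\phi)-n_{\mathbf p}(\phi)=\epsilon(\y)-\epsilon(\x).
\end{equation}
Here $\epsilon\colon\mathbb T_\alpha\cap\mathbb T_\beta\to\{0,1\}$ is the indicator function either of the generators containing $q$ or of those not containing $q$. Which of the two it is depends on the orientation of $D$, and will not matter.

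\begin{lem}\label{lem:gradings}
Every generator satisfies $a_K(\x)=a_L(\x)+\epsilon(\x)-\frac12$.
\end{lem}

\begin{proof}
We show that $a_K(\x)-a_L(\x)$ depends only on the local model in $N$ and on whether $\x$ contains $q$. We then compute one example.

Suppose first that $q\in\x$. Choose the gradient-like vector field to be a fixed model on $N$, with minima at the $e_i$, maxima at the $e_i'$, and the critical points of $\alpha_0$ and $\beta_0$ at $(0,0,\mp\frac12)$. The flowline through $q$ lies in $N$, and the flowlines through the other points of $\x$ miss $N$. So the fields $v_\x$ for $K$ and for $L$ agree outside $N$, and are fixed models inside $N$.

Choose generic sections of the two plane fields $v_\x^\perp$ which are meridional near the links, agree outside $N$, and are fixed models on $N$. Their zero sets are 1-cycles $Z_K$ and $Z_L$, and $Z_K-Z_L$ is a cycle in $N$. Up to the sign convention of Section~\ref{subsec:gradings},
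\[2a_K(\x)-2a_L(\x)=(S_L+B)\cdot Z_K-S_L\cdot Z_L=S_L\cdot(Z_K-Z_L)+B\cdot Z_K.\]
The first term on the right is the linking number of $Z_K-Z_L$ with $L\cap N$ in the ball $N$. Thus both terms depend only on the model.

Now suppose that $q\notin\y$, and pick $\x$ containing $q$. Up to a universal sign, the values of $a_K-a_L$ at $\x$ and $\y$ differ by $B\cdot\eta(\x,\y)$. The band meets $\as\cup\bs$ only at $q$, and near $q$ the curves $\alpha_0$ and $\beta_0$ lie on opposite sides of it. The cycle $\eta(\x,\y)$ turns from $\beta_0$ onto $\alpha_0$ at $q$ exactly once. So this intersection number is $\pm1$, with a sign depending only on the model.

For the example, let $\Sigma=S^2$, and let $\alpha_0$ and $\beta_0$ be two circles meeting in two points. Then $L$ is the unlink and $K$ is the unknot. Both generators have $a_L=0$, and they have $a_K=\pm\frac12$. By \eqref{eq:vertex}, the one with $a_K=\frac12$ has $\epsilon=1$.
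\end{proof}

\subsection{Computing the square of the differential}
Assign the variable $U_i$ to $w_i$, the variable $P_i$ to $p_i$, and a single variable $V$ to both $z_0$ and $z_1$. By Lemma~\ref{lem:square},
\begin{equation}\label{eq:curvature}
\d^2=V(P_0U_0+P_1U_1+P_0U_1+P_1U_0)=V(U_0+U_1)(P_0+P_1).
\end{equation}
Let $C^e_j$ be the $\kk$-span of the generators with $\epsilon=e$ and $a_L=j$. It is zero unless $e\in\{0,1\}$. Expand $\d=\sum_M M\,\d_M$ as a sum over monomials $M$. If $M$ has total degrees $k$, $l$ and $n$ in the variables $U_i$, $P_i$ and $V$ respectively, then \eqref{eq:vertex} gives
\begin{equation}\label{eq:degrees}
\d_M\colon C^e_j\longrightarrow C^{\,e+k-l}_{\,j+l-n}.
\end{equation}
In particular, $\d_M=0$ unless $|k-l|\le 1$. We may therefore substitute $1$ for both $P_i$, or for both $U_i$, in the power series. Setting $P_i=1$ and $U_i=U$ gives the complex of $K$. Setting $U_i=1$ and $P_i=V=0$ gives the complex for $\HFL(L)$.

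\begin{lem}\label{lem:reduced}
We may replace the spaces $C^e_j$ by smaller ones, keeping \eqref{eq:curvature} and \eqref{eq:degrees}, so that the constant term of $\d$ vanishes and the following hold.
\begin{enumerate}
\item\label{it:L} $\HFL(L,[S_L],j)$ is the homology of $\d_{U_0}+\d_{U_1}\colon C^0_j\to C^1_j$, and $A_\lambda$ is induced by $\d_{U_0}$.
\item\label{it:K} $\HFt(K,[S_K],j+\frac12)$ is the homology of $\d_{P_0}+\d_{P_1}\colon C^1_j\to C^0_{j+1}$.
\item\label{it:maps} On $\HFt(K)$, the map $\Psi$ is induced by $\d_V+\d_{VP_0}+\d_{VP_1}$. The map $\Phi$ is induced by the sum of $\d_{U_0}+\d_{U_1}$ and terms which increase $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $W$ for the right side of \eqref{eq:curvature}. Using the $\Z/2$-grading, regard $\d$ as a pair of matrices whose product in either order is $W$. An entry with nonzero constant term is a unit. If there is such an entry, homogeneous row and column operations put its matrix in the block form $(1)\oplus\d'$. The two equations for the product force the other matrix to have the form $(W)\oplus\d''$. The rank two summand which splits off becomes contractible under both substitutions, so we delete it. By the Leibniz rule, this does not change the maps on homology induced by derivatives of $\d$. After finitely many steps the constant term vanishes.

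The formulas for the two differentials, and for $\Phi$ and $\Psi$, are obtained by listing the monomials allowed by \eqref{eq:degrees}. The grading in \eqref{it:K} comes from Lemma~\ref{lem:gradings}. Finally, represent $\lambda$ by an arc in $D$ which runs from $p_0$ through the quadrant of $w_0$ to $p_1$. If $\phi$ misses $\mathbf p$, then $m(\lambda,\phi)=\pm n_{w_0}(\phi)$. Hence $A_\lambda$ is the derivative of $\d$ with respect to $U_0$, evaluated at $U_i=1$ and $P_i=V=0$. This derivative is $\d_{U_0}$.
\end{proof}

We work with this reduced complex for the rest of the paper.

\section{Relations in the top Alexander grading}\label{sec:relations}

We keep the notation of Section~\ref{sec:band} for the next three lemmas. The first transfers the adjunction inequality to the spaces $C^e_j$.

\begin{lem}\label{lem:vanish}
Suppose that $\HFL(L)$ vanishes in gradings greater than $g$, and that $\HFt(K)$ vanishes in gradings greater than $g+\frac12$. Then $C^0_j=C^1_j=0$ for all $j>g$.
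\end{lem}

\begin{proof}
Otherwise, let $j>g$ be maximal with $C^0_j\oplus C^1_j\neq0$. By Lemma~\ref{lem:reduced}\eqref{it:L}, the spaces $C^0_j$ and $C^1_j$ are isomorphic, so $C^1_j\ne0$. Since $C^0_{j+1}=0$, Lemma~\ref{lem:reduced}\eqref{it:K} gives $\HFt(K,[S_K],j+\frac12)=C^1_j\neq0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:action}
Suppose that $\HFL(L)$ vanishes in gradings greater than $g$, and that $\HFt(K)$ vanishes in gradings greater than $g-\frac12$. Then $A_\lambda=0$ on $\HFL(L,[S_L],g)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:vanish} we have $C^0_{g+1}=0$, and so $C^1_g=\HFt(K,[S_K],g+\frac12)=0$. In grading $g$, the map $\d_{U_0}$ which induces $A_\lambda$ takes values in $C^1_g$.
\end{proof}

We now differentiate \eqref{eq:curvature}.

\begin{lem}\label{lem:derivative}
In addition to the hypotheses of Lemma~\ref{lem:vanish}, suppose that $A_\lambda=0$ on $\HFL(L,[S_L],g)$. If $x\in\HFt(K,[S_K],g+\frac12)$ and $\Psi(x)=0$, then $x$ is in the image of $\Phi$.
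\end{lem}

\begin{proof}
By Lemma~\ref{lem:vanish}, the group in question is $C^1_g$. The class $\Psi(x)$ is represented by the sum of
\[\d_Vx\in C^1_{g-1}\qquad\text{and}\qquad(\d_{VP_0}+\d_{VP_1})x\in C^0_g.\]
All boundaries in this grading of the complex for $\HFt(K)$ lie in $C^0_g$. Hence $\Psi(x)=0$ implies $\d_Vx=0$.

Fix $i\in\{0,1\}$. Apply \eqref{eq:curvature} to $x$, differentiate with respect to $U_i$, $V$ and $P_0$, and set all variables to zero. The result is
\[x=\sum_{M'M=U_iVP_0}\d_{M'}\d_Mx.\]
There are eight terms. The two with $M=1$ or $M'=1$ vanish because the complex is reduced. The terms with $M=U_i$ or $M=U_iV$ vanish because $\d_Mx$ would have $\epsilon=2$. The terms with $M=P_0$ or $M=U_iP_0$ vanish because $\d_Mx$ would have $j=g+1$. The term with $M=V$ vanishes by the first paragraph. Only $M=VP_0$ is left. Thus the element $y=\d_{VP_0}x\in C^0_g$ satisfies
\[\d_{U_0}y=\d_{U_1}y=x.\]

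By Lemma~\ref{lem:reduced}\eqref{it:L}, this says that $y$ is a cycle in the complex for $\HFL(L,[S_L],g)$, and that $A_\lambda[y]=[x]$. By hypothesis, $x$ is then a boundary in that complex. So
\[x=(\d_{U_0}+\d_{U_1})y'\qquad\text{for some }y'\in C^0_g.\]
Every element of $C^0_g$ is a cycle in the complex for $\HFt(K)$. The terms of $\Phi$ which increase $j$ vanish on $y'$, by Lemma~\ref{lem:vanish}. Therefore $\Phi[y']=x$.
\end{proof}

To arrange the hypothesis on $A_\lambda$, we use two bands whose cores together form a closed curve.

\begin{prop}\label{prop:main}
Let $K$, $S$, $g$ and $\kk$ be as in Theorem~\ref{thm:D}. If $x\in\HFK(K,[S],g)$ and $\Psi(x)=0$, then $x$ is in the image of $\Phi$.
\end{prop}

\begin{proof}
We choose a nonseparating simple closed curve $\zeta\subset S$. If $\kk=\Lambda$, any such curve will do. If $\kk=\F$, the kernel of $H_1(S;\Z)\to H_1(Y;\Q)$ is a nonzero direct summand, so it contains a primitive class. Since $\d S$ is connected, this class is represented by a nonseparating simple closed curve, which we take to be $\zeta$.

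Pick a properly embedded arc in $S$ which meets $\zeta$ once, and let $B$ be a neighborhood of it in $S$. Let $S_L$ be the closure of $S\setminus B$, and let $L=\d S_L$. Then $S_L$ is connected, $\chi(S_L)=2-2g$, and $L$ has two components. The curve $\zeta$ is the union of the arcs
\[\lambda=\zeta\cap B\qquad\text{and}\qquad\lambda'=\zeta\cap S_L,\]
each of which joins the two components of $L$. By Proposition~\ref{prop:known}\eqref{it:adj}, $\HFL(L)$ vanishes in gradings greater than $g$.

Let $B'$ be a neighborhood of $\lambda'$ in $S_L$. Surgery on $L$ along $B'$ gives a knot $K'$, which bounds the closure $S'$ of $S_L\setminus B'$. With $B'$ oriented so that $\d B'=K'-L$, we have $[S']=[S_L+B']$. Since $\chi(S')=3-2g$, the group $\HFt(K')$ vanishes in gradings greater than $g-\frac12$. Lemma~\ref{lem:action}, applied to $(L,B')$, shows that $A_{\lambda'}=0$ on $\HFL(L,[S_L],g)$. By Lemma~\ref{lem:closedcurve},
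\[A_\lambda+A_{\lambda'}=A_\zeta=0,\]
so $A_\lambda$ also vanishes on this group.

Surgery on $L$ along $B$ gives $K$, and $S=S_L+B$. The group $\HFt(K)$ vanishes in gradings greater than $g+\frac12$, so Lemma~\ref{lem:derivative} applies to $(L,B)$. By Lemma~\ref{lem:quasi}, its conclusion for $\HFt(K,[S],g+\frac12)$ gives the stated conclusion for $\HFK(K,[S],g)$.
\end{proof}

\section{Floer simple knots}\label{sec:simple}

\subsection{The rank inequality}

\begin{mainthm}{\ref{thm:D}}
Let $S$ be a connected Seifert surface of genus $g\ge1$ for $K$. If $\kk=\Lambda$, or if $\kk=\F$ and $H_1(S;\Q)\to H_1(Y;\Q)$ is not injective, then
\[\dim\HFK(Y,K)\ge\dim\HF(Y)+2\dim\HFK(Y,K,[S],g).\]
\end{mainthm}

\begin{proof}
Write $H_j=\HFK(K,[S],j)$. Proposition~\ref{prop:main} gives
\[\rk(\Psi|_{H_g})+\rk(\Phi|_{H_{g-1}})\ge\dim H_g.\]
Exchanging the two basepoints reverses the orientation of $K$ and exchanges $\Phi$ with $\Psi$. The Alexander grading of the reversed knot with respect to $-S$ is the negative of the original one. So the same proposition gives
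\[\rk(\Phi|_{H_{-g}})+\rk(\Psi|_{H_{1-g}})\ge\dim H_{-g}=\dim H_g.\]
The maps $\Phi$ and $\Psi$ are homogeneous, and $g\neq1-g$. Adding the two inequalities therefore yields $\rk\Phi+\rk\Psi\ge2\dim H_g$. Now apply Lemma~\ref{lem:ranks}.
\end{proof}

\subsection{Twisted coefficients}
The prime decomposition of the knot exterior lets us write
\begin{equation}\label{eq:prime}
(Y,K)=(Y_1,K)\#Y_2,
\end{equation}
where the exterior of $K$ in $Y_1$ is irreducible. The knot $K$ is nullhomologous in $Y_1$, and it is nontrivial there if it is nontrivial in $Y$.

\begin{mainthm}{\ref{thm:A}}
A nullhomologous knot $K\subset Y$ satisfies $\dim\HFK(Y,K;\Lambda)=\dim\HF(Y;\Lambda)$ if and only if it is the unknot or $Y\setminus K$ contains a nonseparating sphere. In the second case both sides are zero.
\end{mainthm}

\begin{proof}
Equality holds for the unknot. The complement of $K$ contains a nonseparating sphere exactly when $Y_2$ does. In that case both sides vanish, by Proposition~\ref{prop:known}\eqref{it:closed} and \eqref{it:sum}.

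Suppose that $K$ is nontrivial and that there is no such sphere. Let $S\subset Y_1$ be a Seifert surface of minimal genus $g\ge1$. By Proposition~\ref{prop:known}\eqref{it:top}, the group $\HFK(Y_1,K,[S],g)$ is nonzero. Theorem~\ref{thm:D} then gives $\dim\HFK(Y_1,K)>\dim\HF(Y_1)$. Passing to $Y$ multiplies both sides by $\dim\HF(Y_2;\Lambda)$, which is positive.
\end{proof}

\subsection{Untwisted coefficients}
Over $\F$, Theorem~\ref{thm:D} says nothing about a Seifert surface whose homology injects into that of $Y$. We get around this by varying the relative homology class of the surface.

\begin{lem}\label{lem:surfaces}
Let $K\subset Y$ be a nontrivial nullhomologous knot whose exterior $X$ is irreducible and contains no nonseparating torus. Then $K$ has a connected Seifert surface $S$, of minimal genus in its relative homology class, such that $H_1(S;\Q)\to H_1(Y;\Q)$ is not injective.
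\end{lem}

\begin{proof}
Suppose not. Since $K$ is nullhomologous, the lattice $G=H_2(X)$ maps isomorphically to $H_2(Y)$ and injectively to $H_2(X,\d X)$. The classes in $H_2(X,\d X)$ whose boundary is the longitude form a coset $\mathcal S$ of $G$.

The Thurston norm \cite{Thurston} is nondegenerate on $G\otimes\mathbb R$. Indeed, its null space is spanned by integral classes. A nonzero class in $G$ of norm zero would be represented, after joining boundary components in pairs by annuli, by a union of spheres and tori, one of which is nonseparating. It follows that $\mathcal S$ has only finitely many elements of norm at most $b_1(Y)$.

Each $\sigma\in\mathcal S$ has a norm-minimizing representative with a single boundary component. Write it as $S\sqcup F$, where $S$ is a connected Seifert surface and $F$ is closed, and possibly empty. By the triangle inequality, $S$ is norm-minimizing in its own class. Since $K$ is nontrivial, $S$ has positive genus, and this genus is minimal in the class $[S]$. By our assumption, $H_1(S;\Q)$ injects into $H_1(Y;\Q)$. So the norm $2g(S)-1$ of $[S]$ is less than $b_1(Y)$. As $\sigma$ varies, $[S]$ therefore takes only finitely many values $[S_1],\dots,[S_r]$.

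Let $G_k\subset G$ be the kernel of the homomorphism $G\to H_1(Y;\Q)$ given by intersecting with $[S_k]$. If $[S]=[S_k]$, then $[F]\in G_k$, because $F$ and $S$ are disjoint. Hence
\[\mathcal S=\bigcup_{k=1}^r\big([S_k]+G_k\big).\]
The map $H^1(Y;\Q)\to H^1(S_k;\Q)$ is dual to an injection, so it is onto. By Poincar\'e duality, some class in $G$ meets $S_k$ in a nonzero element of $H_1(S_k;\Q)$, and this element remains nonzero in $H_1(Y;\Q)$. Thus each $G_k$ has smaller rank than $G$. This is a contradiction, since a lattice is not a finite union of cosets of subgroups of smaller rank.
\end{proof}

\begin{mainthm}{\ref{thm:B}}
If a nontrivial nullhomologous knot $K\subset Y$ is Floer simple over $\F$, then $2g(K)\le b_1(Y)$, and the exterior of $K$ contains a nonseparating incompressible torus.
\end{mainthm}

\begin{proof}
Decompose $(Y,K)$ as in \eqref{eq:prime}. By Proposition~\ref{prop:known}\eqref{it:closed} and \eqref{it:sum}, the knot $K$ is Floer simple in $Y_1$. Let $S\subset Y_1$ be any connected Seifert surface of minimal genus in its relative homology class. By Proposition~\ref{prop:known}\eqref{it:top} and Theorem~\ref{thm:D}, the map $H_1(S;\Q)\to H_1(Y_1;\Q)$ must be injective. In particular,
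\[2g(K)\le 2g(S)\le b_1(Y_1)\le b_1(Y).\]
Lemma~\ref{lem:surfaces} now shows that the exterior of $K$ in $Y_1$ contains a nonseparating torus. A nonseparating torus in an irreducible manifold is incompressible, and it stays incompressible after taking the connected sum with $Y_2$.
\end{proof}

\subsection{Links}
For a nullhomologous oriented link $L\subset Y$ with $n$ components, $\HFK(Y,L)$ is by definition the knot Floer homology of the knotification
\[\kappa(L)\subset Y\#(\#^{n-1}S^1\times S^2),\]
which is obtained by joining the components of $L$ with bands running over $n-1$ new 1-handles \cite[Sec.~2.1]{OSKnots}.

\begin{maincor}{\ref{cor:C}}
If $Y$ is a rational homology sphere, then $\dim\HFK(Y,L)=2^{n-1}\dim\HF(Y)$ if and only if $L$ is the unlink.
\end{maincor}

\begin{proof}
The equality says that $\kappa(L)$ is Floer simple, which is true for the unlink. We prove the converse by induction on $n$. The case $n=1$ follows from Theorem~\ref{thm:B}.

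In general, Theorem~\ref{thm:B} gives a connected Seifert surface for $\kappa(L)$ of genus $g$ with $2g\le n-1$. The belt sphere of each 1-handle meets $\kappa(L)$ in two points, so it meets the surface in one arc and some circles. We remove the circles by surgery along innermost disks disjoint from the arc, and discard any closed components. This does not increase the genus. Cutting along the $n-1$ arcs then gives a Seifert surface for $L$ of Euler characteristic at least
\[(1-2g)+(n-1)\ge1.\]
One of its components is therefore a disk, and $L$ is the split union of an unknot with a nullhomologous link $L'$. Since $\dim\HFK(Y,L)=2\dim\HFK(Y,L')$, the link $L'$ is an unlink by induction.
\end{proof}

\end{document}
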